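\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{mathrsfs}

\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Suc}{\operatorname{Suc}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\cQ}{\mathscr Q}

\begin{document}

\title[Zero-Dimensional Metrizable Groups]{Zero-Dimensional Metrizable Groups\\ of Every Covering Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\in\mathbb N\cup\{\infty\}$, a metrizable Boolean topological group $G$ with $\ind G=0$ and $\dim G=n$ is constructed in ZFC. It follows that $\ind\le\Ind=\dim$ is the only relation between the three classical dimensions of metrizable Abelian groups.
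\end{abstract}

\maketitle

\begin{definition}
A nonempty Tychonoff space $X$ is called \emph{zero-dimensional} if $\ind X=0$, that is, if the clopen subsets of $X$ form a base. The \emph{dimension gap} of a metrizable space $X$ with $\ind X<\infty$ is the difference $\dim X-\ind X$.
\end{definition}

A basic question in the dimension theory of topological groups is how far a clopen base restricts the covering dimension. A zero-dimensional $\mathbb R$-factorizable group is strongly zero-dimensional (see \cite{Sh} and \cite[Section~8.8]{AT}). Sipacheva's product of two $\mathbb R$-factorizable groups \cite{S23} fails to be $\mathbb R$-factorizable because it violates this implication, and the same example refutes the product and subgroup theorems for the covering dimension of groups~\cite{S25}. That group is not metrizable.

The first metrizable space with a positive gap is due to Roy~\cite{Roy}, and a simpler one is due to Kulesza~\cite{Ku1}. In both spaces the gap equals~$1$. Mr\'owka~\cite{Mr} obtained the gap~$2$ and Kulesza~\cite{Ku2} obtained all gaps, but only under a hypothesis which contradicts CH and whose consistency was derived from a large cardinal~\cite{Do}. For groups there is a further obstacle: a zero-dimensional metrizable space need not embed in any zero-dimensional metrizable group. This was shown by Sipacheva~\cite{S06}, who also found a criterion for such an embedding to exist. She used it to construct a metrizable group with $\ind G=0<\dim G$, answering a question which goes back to Mishchenko. We prove here, with no additional axioms, that the gap of a metrizable group can take any value.

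Below, $\mathbb N=\{1,2,\dots\}$, $\omega=\mathbb N\cup\{0\}$, and $y|k$ is the initial segment of length $k$ of a sequence $y$. We use the following properties of metrizable spaces \cite[Chapter~4]{En}. They satisfy $\ind\le\Ind=\dim$. The dimension $\dim$ is monotone, is determined locally, and obeys the countable closed sum theorem. A space with a $\sigma$-discrete clopen base has $\dim\le0$, and a space has $\dim\le n$ if and only if it is a union of $n+1$ subspaces with $\dim\le 0$.

Our goal is to prove the following statement.

\begin{theorem*}
For every $n\in\mathbb N\cup\{\infty\}$, there is a Boolean topological group $G$ such that
\begin{enumerate}
\item[\textup{(i)}] $G$ is metrizable;
\item[\textup{(ii)}] $\ind G=0$;
\item[\textup{(iii)}] $\Ind G=\dim G=n$.
\end{enumerate}
Moreover, whenever $0\le k\le n\le\infty$, there is a metrizable Abelian group $G$ with $\ind G=k$ and $\Ind G=\dim G=n$.
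\end{theorem*}

We first reduce the problem to one about spaces. The hypothesis of the next lemma is the embeddability condition of~\cite{S06}. Since we need a Boolean group and an upper bound for its dimension, we give a proof. It applies the greedy matching algorithm to Graev's norm.

\begin{lemma}[{cf.~\cite{S06}}]
\label{lem1}
Suppose that the topology of a nonempty Hausdorff space $X$ is generated by a uniformity having a countable base of clopen subsets of $X\times X$. Then $X$ embeds in a metrizable Boolean group $G$ with $\ind G=0$ and $\dim G\le\sup_k\dim X^k$.
\end{lemma}

\begin{proof}
Take a base of symmetric clopen entourages $E_j$, $j\in\omega$, with $E_0=X^2$ and $E_{j+1}\circ E_{j+1}\circ E_{j+1}\subset E_j$. Put $q(x,y)=2^{-j/3}$ for $(x,y)\in E_j\setminus E_{j+1}$ and $q(x,x)=0$. The function $q$ is locally constant off the diagonal. The usual chain construction (see the proof of \cite[Lemma~6.12]{Ke}) gives a compatible metric between $q^3/2$ and $q^3$. Let $\rho$ be its cube root. Then both $\rho$ and $\rho^3$ are metrics, and $\rho\le q\le 2^{1/3}\rho$.

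Let $G$ be the group of finite subsets of $X$ of even cardinality under symmetric difference. Let $\|F\|$ be the least total $\rho$-length of a perfect matching of $F$. The union of matchings of $F$ and $F'$ splits into cycles and paths which pair off the points of $F\vartriangle F'$. Hence $\|\cdot\|$ is a group norm, and we give $G$ its topology. For a fixed $x_0\in X$, the map $x\mapsto\{x\}\vartriangle\{x_0\}$ is an isometric embedding.

A \emph{greedy step} removes from a set a pair $\{a,b\}$ with the least value of $q$, at the cost $q(a,b)$. Let $N(F)$ be the least total cost of reducing $F$ to $\varnothing$ by greedy steps. The function $N$ takes countably many values, and $N(F)\ge\|F\|$. We show that it is continuous.

Given $F\in G$, take $\eta>0$ such that distinct points $x,y\in F$ satisfy $\rho(x,y)>3\eta$ and $q$ is constant on the product of their $\eta$-balls. Suppose that $\varepsilon=\|F\vartriangle F'\|<\eta/4$. Define the \emph{weight} of a perfect matching of the disjoint union $F\sqcup F'$ as its total length, with the edges touching $F$ counted with the factor $1/4$. There is a matching of weight at most $\varepsilon$. In any such matching, each point of $F$ is paired with a point of $F'$ at distance at most $4\varepsilon$. Call these points of $F'$ \emph{partners}; they are more than $\eta$ apart.

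Suppose that $F'$ has other points as well, and let a greedy step remove $\{a,b\}$ from $F'$ at the cost $c$. Each edge inside $F'$ has length at least $2^{-1/3}c$. Thus $c\le2^{1/3}\varepsilon<\eta$, and $a$ and $b$ are not both partners. If $\{a,b\}$ is an edge, we delete it, and the weight drops by at least $c/4$. Otherwise, we replace the edges $\{a,a'\}$ and $\{b,b'\}$, of lengths $\alpha$ and $\beta$, by $\{a',b'\}$. If both lie inside $F'$ and $\alpha\ge\beta$, then
$$
\rho(a',b')^3\le\alpha^3+\beta^3+c^3\le\alpha^3+3\beta^3\le(\alpha+\tfrac35\beta)^3,
$$
and the weight drops by at least $\frac25\beta\ge c/4$. If, say, $a'\in F$, then it drops by at least $\beta-(c+\beta)/4\ge c/4$.

Consequently, every greedy reduction of $F'$ reaches, at a cost of at most $4\varepsilon$, a set $F''$ consisting of partners only. By the choice of $\eta$ we have $N(F'')=N(F)$, whence $N(F)\le N(F')\le N(F)+4\varepsilon$. So $N$ is continuous. The sets $\{N<r\}$, where $r>0$ is not a value of $N$, form a clopen base at zero, and $\ind G=0$.

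We have seen that every set close to $F$ has a point close to each point of $F$. Therefore, $G_k=\{F\in G:|F|\le 2k\}$ is closed, and $G_k\setminus G_{k-1}$ is locally homeomorphic to $X^{2k}$. The bound for $\dim G$ follows from the sum theorem.
\end{proof}

From now on we fix $n\in\mathbb N$, put $d=n+1$, and endow $I=[0,1]^d$ with the maximum metric. We need two kinds of Bernstein sets. The first is obtained by the method of Anderson and Keisler~\cite{AK} and serves only to make the dimension exactly~$n$.

\begin{lemma}
\label{lem2}
There is a set $K\subset I$ which meets every uncountable closed subset of $I$ and satisfies $\dim K^k\le n$ for all $k\in\mathbb N$.
\end{lemma}

\begin{proof}
For each $k$, fix a $dk\times dk$ matrix $M_k$ with algebraically independent entries. Prescribing rational values to $d$ coordinates of $M_k(t_1,\dots,t_k)$, where $t_i\in\mathbb R^d$, gives an equation $A_1t_1+\dots+A_kt_k=b$ in which the sum of any nonempty subfamily of the matrices $A_i$ is invertible. There are countably many such equations. Enumerate the uncountable closed sets in type $2^\omega$, and recursively choose a point in each so that no tuple of chosen points, with repetitions allowed, satisfies any of the equations. At every step fewer than $2^\omega$ points are forbidden. If $K$ is the resulting set, then $M_k$ embeds $K^k$ in the set of points with at most $n$ rational coordinates, whose dimension is~$n$.
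\end{proof}

The second kind rests on a well-known theorem of Stone~\cite{St} on the cardinality of closed sets.

\begin{lemma}
\label{lem3}
Let $\theta_0<\theta_1<\cdots$ be infinite cardinals whose supremum $\nu$ is a strong limit cardinal. Then the product $B=\prod_k\theta_k$ of discrete spaces has $\nu$ pairwise disjoint subsets, each of which meets every closed set $F\subset B$ with $|F|>\nu$ in $2^\nu$ points.
\end{lemma}

\begin{proof}
Given such an $F$, call a finite sequence large if more than $\nu$ points of $F$ extend it. All but at most $\nu$ points of $F$ have only large initial segments. Since $\theta_k^\omega<\nu$, every large sequence has, for each $k$, more than $\theta_k$ large extensions of some common length. Hence $|F|=\prod_k\theta_k=\nu^\omega=2^\nu$. There are only $2^\nu$ closed sets, so we can recursively choose distinct points $p(F,i,\alpha)\in F$ for all such $F$, all $i<\nu$, and all $\alpha<2^\nu$. The $i$th set consists of the points $p(F,i,\alpha)$.
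\end{proof}

We turn to the space to which Lemma~\ref{lem1} will be applied. It lies over $I$, and its points carry labels attached to small cubes. Near the outer boundary of its domain a label is replaced by a point of a Baire space, which is required to lie in a Bernstein set; this device is borrowed from Mr\'owka~\cite{Mr}. Across the boundary of the cube itself, a label is determined by longer and longer initial segments, which play the role of the convergent sequences in Roy's and Kulesza's spaces.

Let $\cQ_0=\{I\}$. For $g\in\mathbb N$, let $\cQ_g$ be a subdivision of $I$ into equal closed cubes of side $\delta_g$ which properly refines $\cQ_{g-1}$. Its members are the cubes of \emph{generation} $g$. Their positions are given by integer vectors, whose residues modulo $2$ we call parities. Order $\cQ_g$ linearly: first by the order of the parents in $\cQ_{g-1}$, then by a fixed order of the parities, and then arbitrarily. The notation $P<Q$ always implies that $P$ and $Q$ are of the same generation. Put $\cQ=\bigcup_{g\ge1}\cQ_g$.

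Choose numbers $0<r_g<\delta_g/2$ so that $1,r_1,r_2,\dots$ are linearly independent over $\mathbb Q$. For $Q\in\cQ_g$, put
\begin{gather*}
U_Q=\{t\in I:\dist(t,Q)<r_g\},\qquad W_Q=\{t\in I:\dist(t,Q)=r_g\},\\
V_Q=\{t\in I:\dist(t,Q)<\delta_g/2\},\qquad T_Q=I\setminus\textstyle\bigcup_{P<Q}P.
\end{gather*}
We call $W_Q$ the \emph{wall} of $Q$. Each of its points has a coordinate in $\mathbb Q\pm r_g$, so that
\begin{equation}
\label{eq1}
\text{no point belongs to walls of more than $d$ generations.}
\end{equation}
Let $Q_g(t)$ be the first cube of generation $g$ containing $t$. Then $t\in T_Q$ if and only if $Q\le Q_g(t)$. Note also that two cubes $P$ and $Q$ of one generation intersect whenever $V_P$ and $V_Q$ do.

A \emph{chain} is a sequence $P_0<\dots<P_r$ in which consecutive cubes intersect. We write $P\unlhd Q$ if there is a chain from $P$ to $Q$, and $P\lhd Q$ if in addition $P\ne Q$. Distinct intersecting cubes have different parities. Hence a chain in $\cQ_g$ has at most $2^d|\cQ_{g-1}|$ terms, however small $\delta_g$ is. We choose $\delta_g$ so small that
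\begin{equation}
\label{eq2}
\operatorname{diam}(V_{P_0}\cup\dots\cup V_{P_r})\le2^{-g}\quad\text{for every chain in }\cQ_g.
\end{equation}

Next we assign cardinals to the cubes. For $Q\in\cQ$, let $M_Q$ be the countable set of all sequences $\mu=(\mu_P)_{P<Q}$ of nonnegative integers. Sequences belonging to different generations are regarded as different. Put $\beta_1=1$. Given the ordinal $\beta_g$, let $N=|\cQ_g|$, and put
$$
\lambda_g=\beth_{\beta_g},\qquad\beta_{g+1}=\beta_g+\omega^{N+1}+2.
$$
For a sequence $\mu=(\mu_1,\dots,\mu_l)$ of generation $g$ with $l\le N$, put
$$
\theta(\mu)=\beth_{\beta_g+\omega^N\mu_1+\omega^{N-1}\mu_2+\dots+\omega^{N-l+1}\mu_l},
$$
where the operations are those of ordinal arithmetic. If $l<N$, let
$$
\nu(\mu)=\sup_{k\in\omega}\theta(\mu^\frown k),\qquad B(\mu)=\prod_{k\in\omega}\theta(\mu^\frown k).
$$
Each $\nu(\mu)$ is a strong limit cardinal, and $\nu(\mu^\frown k)=\theta(\mu^\frown(k+1))$ if $l+1<N$. Therefore,
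\begin{equation}
\label{eq3}
\begin{gathered}
2^\omega\le\lambda_g\le\theta(\mu)<\nu(\mu),\qquad 2^{|B(\mu)|}\le\lambda_{g+1}=\lambda_{g+1}^{\lambda_g},\\
\theta(\mu)\le\theta(\mu')\ \text{ and }\ |B(\mu')|<\nu(\mu)\quad\text{if $\mu'$ properly extends $\mu$}.
\end{gathered}
\end{equation}

The ambient space is a partial product in the sense of Pasynkov~\cite{Pa}.

\begin{definition}
A \emph{coordinate} $j$ consists of open sets $\Omega'_j\subset\Omega_j\subset I$ and an ultrametric space $Y_j$. With each $Q\in\cQ_g$, $g\ge1$, we associate three coordinates of generation $g$:
$$
\begin{array}{c|c|c|c}
j&\Omega_j&\Omega_j'&Y_j\\ \hline
m_Q&T_Q&\varnothing&\omega+1\\
y_Q&V_Q\cap T_Q&U_Q\cap T_Q&\bigoplus_{\mu\in M_Q}B(\mu)\\
s_Q&S_Q&S_Q&\lambda_{g+1}^{<\omega}
\end{array}
$$
Here $\omega+1$ is the convergent sequence, $\lambda_{g+1}^{<\omega}$ is discrete, and
$$
S_Q=\bigcup\{V_R\cap T_R:Q\lhd R\}\subset T_Q\setminus Q.
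$$
The space $Z$ consists of all points $z=(t,(z_j)_{j:\,t\in\Omega_j})$ with $t\in I$ and $z_j\in Y_j$. We write $\pi(z)=t$, say that $z$ lies over $t$, and denote the values $z_j$ by $m_Q(z)$, $y_Q(z)$, and $s_Q(z)$. A basic neighborhood of $z$ consists of the points $z'$ such that $\pi(z')$ is close to $t$ and, for finitely many $j$ with $t\in\Omega_j$, the value $z'_j$ is close to $z_j$, and equals $z_j$ if $t\in\Omega'_j$.
\end{definition}

Enumerate the coordinates by positive integers. Let $D_l$ be the set of pairs $(z,z')$ such that $\dist(\pi(z),\pi(z'))<1/l$ and the following holds for all $j\le l$: if the open $1/l$-ball about $\pi(z)$ or $\pi(z')$ lies in $\Omega_j$, then $\dist(z_j,z'_j)<1/l$, and if it lies in $\Omega'_j$, then $z_j=z_j'$. The sets $D_l$ decrease, and $D_{2l}\circ D_{2l}\subset D_l$. They form a base of a separated uniformity generating the topology of $Z$. Thus $Z$ is metrizable.

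Call a point $z$ over $t$ \emph{admissible} if the following conditions hold for every $Q\in\cQ$ with $t\in T_Q$, where $\mu=(m_P(z))_{P<Q}$:
\begin{enumerate}
\item[(a)] $m_Q(z)=\omega$ if and only if $t\in Q$;
\item[(b)] if $t\in V_Q$, then $y_Q(z)\in B(\mu)$;
\item[(c)] if $t\in S_Q$, then $s_Q(z)\in\prod_{k<m_Q(z)}\theta(\mu^\frown k)$, and if $t\in S_Q\cap U_Q$, then $s_Q(z)=y_Q(z)|m_Q(z)$.
\end{enumerate}
Condition (a) for the cubes $P<Q$ ensures that $\mu\in M_Q$.

Let $Q\in\cQ_g$. The following coordinates are \emph{low for $Q$}: all coordinates of generations less than $g$, all $m_P$ and $s_P$ with $P\in\cQ_g$, and all $y_P$ with $P>Q$. The remaining coordinates other than $y_Q$ are \emph{high for $Q$}. The \emph{$Q$-signature} of a point $z$ over $T_Q$ is the restriction of $z$ to those low coordinates which are defined at $\pi(z)$. By (a), the signature of an admissible point determines $Q_g(\pi(z))$.

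For $\mu\in M_Q$, let $\Xi(\mu)$ be the set of $Q$-signatures of the admissible points with $(m_P(z))_{P<Q}=\mu$. We claim that
\begin{equation}
\label{eq4}
|\Xi(\mu)|\le\nu(\mu).
\end{equation}
Indeed, the coordinates of earlier generations take at most $\lambda_g$ values. By \eqref{eq3}, the entries of $s_P(z)$ are less than $\theta(\mu)$ for $P<Q$ and less than $\nu(\mu)$ for $P\ge Q$. Finally, for $P>Q$, the value $y_P(z)$ lies in one of the countably many sets $B(\mu')$ with $\mu'$ properly extending $\mu$. It is for the sake of \eqref{eq4} that the cardinal attached to $Q$ depends on $\mu$.

By Lemma~\ref{lem3}, each $B(\mu)$ has pairwise disjoint subsets $L(\mu)$ and $L(\mu,\xi)$, $\xi\in\Xi(\mu)$, each of which meets every closed set of cardinality greater than $\nu(\mu)$ in $2^{\nu(\mu)}$ points. Let $X\subset Z$ consist of the admissible points $z$ over points $t\in K$ which satisfy, for all $Q$ and $\mu$ as in (a)--(c), two more conditions:
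\begin{enumerate}
\item[(d)] if $t\in U_Q$, then $y_Q(z)\in L(\mu)$;
\item[(e)] if $t\in W_Q$, then $y_Q(z)\in L(\mu,\xi)$, where $\xi$ is the $Q$-signature of $z$.
\end{enumerate}

\begin{lemma}
\label{lem4}
For every $k\in\mathbb N$, $\dim X^k\le n$.
\end{lemma}

\begin{proof}
The space $Z^k$ is obtained from $I^k$ by means of countably many coordinates in the same way as $Z$ is obtained from $I$. Since $K^k$ is a union of $n+1$ zero-dimensional sets, it suffices to show that the part of $Z^k$ over a zero-dimensional set $E\subset I^k$ has a $\sigma$-discrete clopen base.

Let $C$ belong to a countable clopen base of $E$, and let $l\in\mathbb N$. Declare points $z$ and $z'$ over $C$ equivalent if, for all $j\le l$, we have $\dist(z_j,z_j')<1/l$ when $C\subset\Omega_j$ and $z_j=z'_j$ when $C\subset\Omega_j'$. The equivalence classes form a discrete clopen family. The union of these families over all $C$ and $l$ is a base.
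\end{proof}

\begin{lemma}
\label{lem5}
The uniformity which $X$ inherits from $Z$ has a countable base of clopen subsets of $X\times X$.
\end{lemma}

\begin{proof}
Fix $l$. Take $g$ such that $2^{-g}<1/l$ and the first $l$ coordinates have generations less than $g$. For $Q\in\cQ_g$, let $J_Q$ be the set of $j\le l$ such that $\Omega_j$ contains the $1/l$-ball about some point of $\bigcup_{P\unlhd Q}V_P$. Define $J'_Q$ in the same way with $\Omega_j'$ in place of $\Omega_j$. By \eqref{eq2} every such ball contains $V_Q$. If $P\lhd Q$, then $J_P\subset J_Q$ and $J'_P\subset J'_Q$.

Let $E_Q$ be the set of pairs $(z,z')$ of points of $X$ over $U_Q\cap T_Q$ such that
\begin{gather*}
y_Q(z)=y_Q(z'),\qquad s_P(z)=s_P(z')\ \text{ for }P\lhd Q,\\
\dist(z_j,z'_j)<1/l\ \text{ for }j\in J_Q,\qquad z_j=z'_j\ \text{ for }j\in J'_Q.
\end{gather*}
The set $E=\bigcup_{Q\in\cQ_g}E_Q$ is open and is contained in $D_l$. The open cover $\{U_Q\cap T_Q:Q\in\cQ_g\}$ of $I$ has a Lebesgue number, so $E\supset D_{l'}\cap X^2$ for large $l'$. It remains to show that $E$ is closed.

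Let pairs $(z^i,z'^i)\in E_Q$ converge to $(z,z')\in X^2$, and put $t=\pi(z)$ and $t'=\pi(z')$. We may assume that $P=Q_g(t)\le Q_g(t')$. Since $y_Q(z^i)=y_Q(z'^i)$, condition (b) gives $m_R(z^i)=m_R(z'^i)$ for all $R<Q$.

Suppose first that $P<Q$. Then $P\lhd Q$, because $t\in V_Q$. Both $t$ and $t'$ belong to $T_P$. The integers $k_i=m_P(z^i)=m_P(z'^i)$ tend to $m_P(z)=\omega$. Hence $m_P(z')=\omega$, and $t'\in P$. So $t,t'\in U_P\cap T_P$, and for large $i$ condition (c) yields
$$
y_P(z)|k_i=y_P(z^i)|k_i=s_P(z^i)=s_P(z'^i)=y_P(z'^i)|k_i=y_P(z')|k_i.
$$
Both $y_P(z)$ and $y_P(z')$ lie in the same summand $B(\mu)$, so they are equal. The other conditions defining $E_P$ are among those defining $E_Q$, and they pass to the limit. Thus $(z,z')\in E_P$.

Now suppose that $P\ge Q$. Then $t,t'\in(U_Q\cup W_Q)\cap T_Q$, and $y_Q(z)=y_Q(z')$ by continuity. Since the sets in (d) and (e) are pairwise disjoint, there are two possibilities. If $t,t'\in U_Q$, then $(z,z')\in E_Q$. Otherwise, $t,t'\in W_Q$, and $z$ and $z'$ have the same $Q$-signature. In that case $Q_g(t')=P>Q$. All coordinates occurring in the definition of $E_P$ are low for $Q$, and therefore $(z,z')\in E_P$.
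\end{proof}

To bound $\dim X$ from below, we show that every open set $O\subset Z$ containing $X$ contains the image of a continuous section of $\pi$ over an $n$-cube. For this, the label of each cube must avoid a small set determined by the labels visible on its wall. Infinitely many labels with larger cardinals are visible there, so this is an infinite free set problem. Unrestricted problems of this kind lead to large cardinals, and this is how they arise in Mr\'owka's example (see~\cite{Do}). Our problem is local, and \eqref{eq1} makes it solvable in ZFC.

For $Q\in\cQ$, let $\Lambda_Q=\prod_{\mu\in M_Q}L(\mu)$ with the discrete topology; its elements are the \emph{labels} of $Q$. A set of labels is \emph{small} if there are sets $F_\mu$ with $|F_\mu|\le\nu(\mu)$ such that each of its elements $u$ satisfies $u(\mu)\in F_\mu$ for some $\mu$. The set $\Lambda_Q$ is not small, and if $Q\in\cQ_g$, then a union of $\lambda_g$ small sets is small. A \emph{labeling} of $A\subset\cQ$ is a point of the topological product $\Lambda_A=\prod_{Q\in A}\Lambda_Q$.

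The set $\Suc Q$ of \emph{successors} of $Q\in\cQ_g$ consists of the cubes $P<Q$ which meet $Q$ and of the cubes $P\in\cQ_h$, $h>g$, with $\dist(P,W_Q)\le2^{-h}$.

\begin{definition}
Let $A\subset\cQ$ and $Q\in A\cap\cQ_g$. A \emph{requirement} at $Q$ is a set $R_Q\subset\Lambda_Q\times\Lambda_{A\cap\Suc Q}$ such that
\begin{enumerate}
\item[(R1)] $\{u\in\Lambda_Q:(u,x)\notin R_Q\}$ is small for every $x\in\Lambda_{A\cap\Suc Q}$;
\item[(R2)] $R_Q$ is a union of at most $\lambda_{g+1}$ closed sets.
\end{enumerate}
A \emph{system} on $A$ is a family $(R_Q)_{Q\in A}$ of requirements. A labeling \emph{satisfies} $R_Q$, or a subset of $R_Q$, if its restriction belongs to that set. A \emph{solution} of the system is a labeling of $A$ satisfying every $R_Q$.
\end{definition}

By \eqref{eq3}, the intersection of at most $\lambda_g$ requirements at a cube of generation $g$ is a requirement. Fixing the labels of some successors also turns a requirement into a requirement. The way in which the next proof selects closed pieces by merging counterexamples is modeled on the tree partition arguments of Rubin and Shelah~\cite{RS}.

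\begin{lemma}
\label{lem6}
Every system on $\cQ$ has a solution.
\end{lemma}

\begin{proof}
For $A\subset\cQ$, let $\Lim A$ be the set of points all of whose neighborhoods meet infinitely many cubes from $A$. Say that $A$ has \emph{rank at most $k$} if each point of $\Lim A$ lies on walls of cubes from $A$ of at most $k$ generations. By \eqref{eq1}, $\cQ$ has rank at most $d$. We prove by induction on $k\ge-1$ that every system on a set $A$ of rank at most $k$ has a solution.

If $k=-1$, then $\Lim A=\varnothing$ and $A$ is finite. By (R1) we can choose the labels one at a time, treating later generations first and each generation in increasing order.

Let $k\ge0$, and let $(R_Q)_{Q\in A}$ be a system. Fix decompositions of the $R_Q$ into closed \emph{pieces} as in (R2). Put $A_g=A\cap\cQ_g$ and $A_{<g}=\bigcup_{h<g}A_h$. A \emph{path} is a nonempty finite sequence of cubes from $A$ in which each cube after the first is a successor of the preceding one. Let $B_g$ be the set of cubes in $A\setminus A_{<g}$ from which some path leads to a successor of a cube in $A_{<g}$. Then
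\begin{enumerate}
\item[($\alpha$)] $B_1=\varnothing$ and $B_g\subset A_g\cup B_{g+1}$;
\item[($\beta$)] $A\cap\Suc Q\subset A_{<g}\cup B_g$ for $Q\in A_{<g}$;
\item[($\gamma$)] no cube in $A\setminus(A_{<g}\cup B_g)$ has a successor in $B_g$.
\end{enumerate}
By \eqref{eq2}, a path starting at $Q\in\cQ_h$ stays within $\sum_{i\ge h}2\cdot2^{-i}$ of $Q$. So each cube in $B_g\cap\cQ_h$ is within $5\cdot2^{-h}$ of the compact set $\bigcup\{W_P:P\in A_{<g}\}$, and this set contains $\Lim B_g$. Hence every subset of $B_g$ has rank at most $k-1$.

We construct increasing labelings $p_g$ of $A_{<g}$ and pieces $C_Q$ of $R_Q$, $Q\in A_{<g}$, with the following property:
\begin{enumerate}
\item[($*_g$)] every system on $B_g$ has a solution $x$ such that $p_g\cup x$ satisfies $C_Q$ for all $Q\in A_{<g}$.
\end{enumerate}
For $g=1$ there is nothing to do. Assume ($*_g$). A \emph{candidate} consists of a labeling of $A_g$ and a piece of $R_Q$ for each $Q\in A_g$. There are at most $\lambda_{g+1}$ candidates. Suppose that none of them yields ($*_{g+1}$), and choose for each a system on $B_{g+1}$ witnessing this. All cubes in $B_{g+1}$ have generation at least $g+1$, so we can intersect these systems, cube by cube, to get a system on $B_{g+1}$. Adding the requirements $R_Q$, $Q\in A_g$, we obtain a system $\Sigma$ on $A_g\cup B_{g+1}$.

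By ($\gamma$), the requirements of $\Sigma$ at cubes outside $B_g$ do not involve the labels of cubes in $B_g$. We satisfy them first on $B_{g+1}\setminus B_g$, by the induction hypothesis, and then on the finite set $A_g\setminus B_g$, by (R1). Substituting the chosen labels into the remaining requirements, we get a system on $B_g$. Applying ($*_g$) to it, we obtain a solution $w$ of $\Sigma$ such that $p_g\cup w$ satisfies $C_Q$ for all $Q\in A_{<g}$.

Consider the candidate formed by the restriction of $w$ to $A_g$ and by pieces of the $R_Q$, $Q\in A_g$, which $w$ satisfies. The restriction of $w$ to $B_{g+1}$ solves the system chosen for this candidate, and $p_g\cup w$ satisfies all the pieces in question. This contradicts the choice of that system. Thus the construction can be continued.

Put $p=\bigcup_gp_g$, and let $Q\in A$. For all large $g$, properties ($*_g$) and ($\beta$) show that $p_g$ extends to a labeling satisfying $C_Q$. Since $C_Q$ is closed, $p$ satisfies $C_Q$, and hence $R_Q$.
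\end{proof}

Given a labeling $x=(x_Q)_{Q\in\cQ}$ and a function $a\colon\cQ\to\omega$, define a section $\sigma_{x,a}\colon I\to Z$ of $\pi$ by giving the coordinates the constant values
$$
m_Q=a(Q),\qquad y_Q=x_Q\bigl((a(P))_{P<Q}\bigr),\qquad s_Q=x_Q\bigl((a(P))_{P<Q}\bigr)\big|a(Q)
$$
on their domains. This section is continuous. Let $z(x,a,t)$ be the point obtained from $\sigma_{x,a}(t)$ by changing $m_{Q_g(t)}$ to $\omega$ for all $g\in\mathbb N$. It satisfies (a)--(d).

\begin{lemma}
\label{lem7}
For every open set $O\subset Z$ containing $X$, there is a labeling $x$ of $\cQ$ such that $z(x,a,t)\in O$ for all $a\colon\cQ\to\omega$ and all $t\in K$.
\end{lemma}

\begin{proof}
Let $Q\in\cQ_g$. A \emph{context} for $Q$ is a triple $c=(a,t,\xi)$ in which $a\colon\cQ\to\omega$, $t\in W_Q\cap T_Q$, and $\xi\in\Xi(\mu_c)$ for $\mu_c=(a(P))_{P<Q}$; we require the domain of $\xi$ to be the set of low coordinates defined at $t$. By \eqref{eq3} and \eqref{eq4}, for each $\mu\in M_Q$ there are at most $\nu(\mu)$ contexts with $\mu_c=\mu$. For $y\in B(\mu_c)$, let $z(x,c,y)$ be obtained from $z(x,a,t)$ by changing the $Q$-signature to $\xi$ and $y_Q$ to $y$. The set
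$$
F(x,c)=\{y\in B(\mu_c):z(x,c,y)\notin O\}
$$
is closed in $B(\mu_c)$, because $t\notin U_Q$. If a high coordinate $y_P$ or $s_P$ is defined at $t$, then $P\in\Suc Q$; for later generations this follows from \eqref{eq2}. So $z(x,c,y)$ depends on $x$ only through the labels of the successors of $Q$. Let $R_Q$ be defined by the condition
$$
x_Q(\mu_c)\notin F(x,c)\quad\text{for every context $c$ with }|F(x,c)|\le\nu(\mu_c).
$$

The count of contexts gives (R1). To check (R2), let $\tau_x(c,y)$ be the least $l$ for which $D_l[z(x,c,y)]\subset O$, or $\infty$ if there is no such $l$. By \eqref{eq3} there are at most $\lambda_{g+1}$ pairs $(x_Q,\tau_x)$, and this pair determines whether $x$ satisfies $R_Q$. The inequality $\tau_x(c,y)\le l$ involves only the first $l$ coordinates, and hence finitely many labels. Therefore, the labelings with a given pair $(x_Q,\tau_x)$ form a closed set. This proves (R2).

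By Lemma~\ref{lem6}, the system $(R_Q)_{Q\in\cQ}$ has a solution $x$. Let $z=z(x,a,t)$, where $t\in K$. By \eqref{eq1} there are only finitely many cubes $Q$ with $t\in W_Q\cap T_Q$. List them as $P_1,\dots,P_r$, with later generations first and each generation in increasing order. For $i<j$, the coordinate $y_{P_i}$ is high for $P_j$, and $y_{P_j}$ is low for $P_i$. For $0\le i\le r$, let $Z_i$ be the set of admissible points which differ from $z$ at most in the coordinates $y_{P_j}$ with $j>i$ and satisfy (e) for these $P_j$. Then $Z_0\subset X\subset O$ and $Z_r=\{z\}$.

Suppose that $Z_{i-1}\subset O$, and take $z'\in Z_i$. Let $Q=P_i$, let $\xi$ be the $Q$-signature of $z'$, and let $c=(a,t,\xi)$. Then $z'=z(x,c,x_Q(\mu_c))$. Changing $y_Q$ does not affect the $P_j$-signatures for $j>i$, so $z(x,c,y)\in Z_{i-1}$ for all $y\in L(\mu_c,\xi)$. Thus the closed set $F(x,c)$ misses $L(\mu_c,\xi)$, whence $|F(x,c)|\le\nu(\mu_c)$. Since $x$ satisfies $R_Q$, we get $z'\in O$. By induction, $z\in O$.
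\end{proof}

It remains to replace the infinite values of the coordinates $m_Q$ by finite ones. This is possible because the order of each generation refines that of the preceding one.

\begin{lemma}
\label{lem8}
Let $O\subset Z$ be open, let $H\subset I$ be closed, and let $x$ be a labeling such that $z(x,a,t)\in O$ for all $a\colon\cQ\to\omega$ and $t\in H$. Then $\sigma_{x,a}(H)\subset O$ for some $a$.
\end{lemma}

\begin{proof}
Say that $a$ is \emph{good} on $\Omega\subset I$ if $\sigma_{x,a}(\Omega\cap H)\subset O$. The coordinates of generation $g$ of $z(x,a,t)$ depend on $a$ only through the values $a(P)$ with $P<Q_g(t)$. Since $O$ is open and $H$ is closed, we obtain the following.
\begin{enumerate}
\item[($*$)] For any $a$ and $t\in I$, there are an $N\in\mathbb N$ and a neighborhood of $t$ on which $a'$ is good whenever, for all $g\le N$, we have $a'(Q_g(t))\ge N$ and $a'(P)=a(P)$ for $P<Q_g(t)$.
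\end{enumerate}

In this proof we also allow the cube $Q=I$, with $T_I=I$. A cube $P$ is \emph{on the left} of $Q$ if $P\subset P'$ and $Q\subset Q'$ for some $P'<Q'$. A partial function $p$ from $\cQ$ to $\omega$ \emph{secures} a set $E\subset I$ \emph{at $Q$} if there are an $N$ and an open set $\Omega\supset E$ such that every extension $a\colon\cQ\to\omega$ of $p$ with $a(P)\ge N$ for all $P\supset Q$ is good on $\Omega$. A \emph{state} is a pair $(Q,p)$ in which the domain of $p$ consists of the cubes on the left of $Q$ and $p$ secures $I\setminus T_Q$ at $Q$. The state is \emph{solvable} if $p$ can be extended to the proper subcubes of $Q$ so as to secure $(I\setminus T_Q)\cup Q$ at $Q$. We must show that the state $(I,\varnothing)$ is solvable.

Let $(Q,p)$ be an unsolvable state, and let $P_1<\dots<P_k$ be the subcubes of $Q$ of the next generation. Put $p_1=p$; then $(P_1,p_1)$ is a state. Suppose that $(P_i,p_i)$ is a state which is solved by an extension $q$ with a bound $N$. Extend $q$ to $p_{i+1}$ by putting $p_{i+1}(P_i)=N$. Then $p_{i+1}$ secures $(I\setminus T_{P_i})\cup P_i$ at $Q$. If $i<k$, then $(P_{i+1},p_{i+1})$ is a state, and if $i=k$, then $(Q,p)$ is solved. Hence one of the states $(P_i,p_i)$ is unsolvable.

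If $(I,\varnothing)$ is unsolvable, we thus obtain unsolvable states $(Q^g,p^g)$ such that $Q^g\in\cQ_g$, $Q^{g+1}\subset Q^g$, and $p^g\subset p^{g+1}$. Let $t$ be the common point of the cubes $Q^g$. If $t\notin T_{Q^h}$ for some $h$, then $p^h$ secures a neighborhood of $t$ at $Q^h$. Otherwise, $Q^g=Q_g(t)$ for all $g$, and ($*$) applied to any extension $a$ of $\bigcup_gp^g$ gives the same conclusion for some $h$. In both cases $p^g$ secures $Q^g$ at $Q^g$ for large $g$. Then $(Q^g,p^g)$ is solvable, a contradiction.
\end{proof}

We can now assemble the example.

\begin{proof}[Proof of the main theorem]
Let $n\in\mathbb N$. We first show that, for each open set $O\subset Z$ containing $X$, there are an $n$-cube $H=[0,1]^n\times\{c\}$ and a continuous section of $\pi$ over $H$ with image in $O$. Take the labeling $x$ given by Lemma~\ref{lem7}. Each coordinate of $z(x,a,t)$, regarded as a partial function of $(a,t)\in\omega^{\cQ}\times I$, takes countably many values, each on a Borel set. The point $z(x,a,t)$ belongs to $O$ if and only if the following holds for some $l$ and some member $\Omega\ni t$ of a fixed countable base of $I$: the set $O$ contains every point over $\Omega$ which agrees with $z(x,a,t)$ in those of the first $l$ coordinates that are defined at $t$. This is a Borel condition on $(a,t)$. Hence the set
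$$
\{t\in I:z(x,a,t)\notin O\text{ for some }a\}
$$
is analytic. It misses $K$, so it contains no uncountable compact set and is therefore countable. Choose $H$ disjoint from it and apply Lemma~\ref{lem8}.

Suppose that $\dim X<n$. Let $\{\Omega^1,\dots,\Omega^r\}$ be an open cover of $I$ by sets of diameter less than $1$. Then $X$ has an open cover by sets $X_i\subset\pi^{-1}(\Omega^i)$, $i\le r$, no $n+1$ of which have a common point. Fix a metric on $Z$, and put
$$
O_i=\{z\in\pi^{-1}(\Omega^i):\dist(z,X_i)<\dist(z,X\setminus X_i)\},
$$
where $\dist(z,\varnothing)=\infty$. These sets are open in $Z$ and cover $X$, and no $n+1$ of them have a common point. Take $H$ and a section for $O=\bigcup_iO_i$. The preimages of the $O_i$ under this section form an open cover of the $n$-cube $H$ in which no member meets two opposite faces and no $n+1$ members have a common point. This contradicts Lebesgue's covering theorem. Thus $\dim X\ge n$.

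By Lemmas~\ref{lem1}, \ref{lem4}, and~\ref{lem5}, $X$ embeds in a metrizable Boolean group $G^{(n)}$ with $\ind G^{(n)}=0$ and $\dim G^{(n)}\le n$. By monotonicity, $\dim G^{(n)}=n$. The product $G^{(\infty)}=\prod_{n\in\mathbb N}G^{(n)}$ is metrizable, Boolean, and zero-dimensional. It contains every $G^{(n)}$, so $\dim G^{(\infty)}=\infty$.

For the last assertion, let $G^{(0)}$ be the trivial group. If $k$ is finite, take $G=G^{(n-k)}\times\mathbb R^k$, where $\infty-k=\infty$. Multiplication by a zero-dimensional space does not change $\ind$, so $\ind G=k$. By Morita's theorem~\cite{Mo}, $\dim(Y\times[0,1])=\dim Y+1$ for every nonempty metrizable space $Y$. Together with the sum theorem, this gives $\dim G=n$. If $k=n=\infty$, take $G=\mathbb R^\omega$.
\end{proof}

\medskip

The zero-dimensional groups constructed above have weight at most $\beth_{\omega^\omega}$, where $\omega^\omega$ is the ordinal power. We have not tried to minimize the weight, and we do not know whether such groups can be completely metrizable.

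\end{document}
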